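\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\En{\mathcal{E}}
\newcommand\LL{\mathcal{L}}
\newcommand\II{\mathcal{I}}
\newcommand\GG{\mathcal{G}}
\newcommand\NN{\mathcal{N}}
\newcommand\dd{\mathfrak{d}}
\newcommand\Id{\mathrm{Id}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Additive energy of regular measures to second order]{The optimal additive energy exponent of regular measures, to second order}
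\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\delta$ be a non-integer with fractional part $\theta$. A $\delta$-regular measure on $\R^d$ with regularity constant $C$ has additive energy $O(r^{\delta+\beta})$ at scale $r$, for some $\beta>0$. We show that for large $C$ the optimal exponent is $\frac{\theta(1-\theta)}{4\log C}(\log\frac{27}{16}+\epsilon)$, where $\epsilon$ is positive and comparable to $(\log C)^{-2/3}$ with absolute constants. We prove the analogous two-term estimate for all higher energies and all Gowers norms.
\end{abstract}

\keywords{Additive energy, Ahlfors--David regular sets, Gowers norms, Brascamp--Lieb inequalities, stochastic localization}

\maketitle

\section{Introduction}

How large can the additive energy of an Ahlfors--David regular measure be, in terms of its regularity constant? We make the question precise using the definitions of \cite{CT}. Balls $B(x,r)$ are closed and Euclidean.

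\begin{definition}[Regular measures]
Let $0<\delta<d$, $C\geq1$ and $0<\alpha\leq1$. A Radon measure $\mu$ on $\R^d$ is \emph{$\delta$-regular on scales $[\alpha,1]$ with constant $C$} if it is supported on a non-empty closed set $X\subset B(0,1)$ and, for all $\alpha\leq r\leq 1$,
\[
\mu(B(x,r))\leq Cr^\delta\quad(x\in\R^d),\qquad \mu(B(x,r))\geq C^{-1}r^\delta\quad(x\in X).
\]
The set $X$ is then also called regular.
\end{definition}

\begin{definition}[Energy and optimal exponent]
Put
\[
\En(\mu,r)\coloneqq\mu^4\big(\{(x_1,x_2,x_3,x_4):|x_1+x_2-x_3-x_4|\leq r\}\big).
\]
Let $\beta(d,\delta,C)$ be the supremum of those $\beta$ for which $\En(\mu,r)\lesssim_{d,\delta,C,\beta}r^{\delta+\beta}$ for all $0<r\leq1$ and all $\mu$ that are $\delta$-regular on scales $[r,1]$ with constant $C$.
\end{definition}

Fixing three of the four variables gives $\En(\mu,r)\leq C^4r^\delta$. For integer $\delta$, a flat disc shows that this exponent cannot be improved. For $d=1$ and $0<\delta<1$, Dyatlov and Zahl \cite{DZ} proved a lower bound for $\beta(1,\delta,C)$ that is quasipolynomial in $C$. They also gave an example in which the exponent is $O_\delta(1/\log C)$. Cladek and Tao improved the lower bound and treated all dimensions.

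\begin{theorem}[Cladek--Tao \cite{CT}]\label{ct}
For $0<\delta<1$ one has $\beta(1,\delta,C)\gtrsim\min(\delta,1-\delta)C^{-25}$. For every $d$ and every non-integer $0<\delta<d$ one has $\beta(d,\delta,C)\geq\exp(-O_{d,\delta}(1+\log^{O_{d,\delta}(1)}C))$.
\end{theorem}

In unpublished work described in \cite{CT} and \cite{Ty}, Murphy came within a factor $\log\log C$, and later $\log\log\log C$, of the order $1/\log C$ on the line. Tyrrell \cite{Ty} reached the order $1/\log C$ for the weaker problem of bounding $X+X$ from below, when $\delta<1$. Qualitative results under more general hypotheses follow from the inverse theorems of Hochman \cite{Ho} and Shmerkin \cite{Shm}.

Our main result determines the optimal exponent in every dimension, up to the value of the constant in its second term.

\begin{theorem}[Two-term estimate for the additive energy exponent]\label{main}
There are absolute constants $0<c_1<c_2$ with the following property. Let $d\geq1$, let $0<\delta<d$ be a non-integer, and put $\theta\coloneqq\delta-\lfloor\delta\rfloor$. If $C$ is sufficiently large depending on $d,\delta$, then
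\[
c_1\frac{\theta(1-\theta)}{(\log C)^{5/3}}\ \leq\ \beta(d,\delta,C)-\frac{\theta(1-\theta)\log\frac{27}{16}}{4\log C}\ \leq\ c_2\frac{\theta(1-\theta)}{(\log C)^{5/3}}.
\]
\end{theorem}

Since $\beta(d,\delta,C)$ is non-increasing in $C$, it follows that $\beta(d,\delta,C)\gtrsim_{d,\delta}1/\log C$ for all $C\geq2$. The most delicate point is the left inequality. It says that no regular measure attains the first-order value, and it identifies the size of the shortfall.

The proof applies to other additive patterns with no extra work. Given linear forms $\psi_1,\dots,\psi_m\colon\Z^n\to\Z$, call $I\subset\{1,\dots,m\}$ a \emph{basis} if $(\psi_i)_{i\in I}$ is an isomorphism from $\Z^n$ to $\Z^I$.

\begin{definition}[Admissible systems]
Let $m>n\geq2$. A system $\Psi=(\psi_1,\dots,\psi_m)$ of non-zero, pairwise non-proportional forms is \emph{admissible} if
\begin{itemize}
\item[(a)] the elements of $GL_n(\Z)$ that permute the pairs $\{\pm\psi_i\}$ do so transitively;
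\item[(b)] the vectors $1_I-1_{I'}$, for bases $I,I'$, span $\{z\in\R^m:\sum z_i=0\}$.
\end{itemize}
Regarding each $\psi_i$ as a vector in $\R^n$, we put
\[
Q\coloneqq\frac nm\sum_i\psi_i\psi_i^T,\qquad\kappa_\Psi\coloneqq\frac12\log\det Q.
\]
Let $\En_\Psi(\mu,r)$ be the $\mu^m$-measure of the set of $(x_1,\dots,x_m)$ for which some $y\in(\R^d)^n$ has $|x_i-\psi_i(y)|\leq r$ for all $i$. Define $\beta_\Psi(d,\delta,C)$ as before, using the bound $\En_\Psi(\mu,r)\lesssim r^{(m-n)\delta+\beta}$.
\end{definition}

\begin{examples}\label{ex}
(i) (Higher energies) Take $y_1,\dots,y_{m-1}$ together with one form $\pm y_1\pm\dots\pm y_{m-1}$, where $m\geq3$. Up to signs, all permutations of the forms are symmetries, and any $m-1$ of the forms are a basis. Here $\det Q=(m-1)^{m-1}/m^{m-2}$. For the system $(y_1,y_2,y_3,y_1+y_2-y_3)$ we have $\En_\Psi(\mu,r)=\En(\mu,4r)$, so $\beta_\Psi=\beta$ and $\det Q=27/16$.

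(ii) (Gowers norms) Let $k\geq2$ and take $y_0+\sum_l\omega_ly_l$ for $\omega\in\{0,1\}^k$. Then $\En_\Psi$ counts approximate parallelepipeds, as the $U^k$ norm does. The symmetries of the cube give (a). The set $\{0,e_1,\dots,e_k\}$ is a basis, and remains one when $e_1$ is replaced by $e_1+e_2$. Since the symmetries act transitively on edges, (b) follows. Here $\det Q=(k+1)^{k+1}/4^k$.
\end{examples}

\begin{theorem}[General patterns]\label{general}
For every admissible $\Psi$ there are $0<c_1<c_2$, depending only on $\Psi$, with the following property. Let $d,\delta,\theta$ be as in Theorem \ref{main}. If $C$ is sufficiently large depending on $d,\delta,\Psi$, and $\Lambda\coloneqq2\log C$, then
\[
\frac{\theta(1-\theta)}{\Lambda}\big(\kappa_\Psi+c_1\Lambda^{-2/3}\big)\leq\beta_\Psi(d,\delta,C)\leq\frac{\theta(1-\theta)}{\Lambda}\big(\kappa_\Psi+c_2\Lambda^{-2/3}\big).
\]
\end{theorem}

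By Example \ref{ex}(i), this contains Theorem \ref{main}. The number $e^{-\kappa_\Psi}$ is the sharp constant in the corresponding inequality of Beckner \cite{Be} and Brascamp--Lieb \cite{BL}. For Gowers norms it was computed by Eisner and Tao \cite{ET}.

Here is the picture behind the theorem. A measure of nearly maximal energy looks like a subspace at most scales. Its local dimension must therefore oscillate between $\lfloor\delta\rfloor$ and $\lfloor\delta\rfloor+1$. The quantity $\log(r^{\delta}/\mu(B(x,r)))$ is confined to an interval of length $\Lambda$, so one oscillation lasts at most $\Lambda/(\theta(1-\theta))$ units of $\log(1/r)$. Each oscillation costs at least $\kappa_\Psi$ in the logarithm of the energy, with equality only for Gaussian profiles. This gives the first term.

A Gaussian profile distributes mass unevenly, so the logarithm of the local mass performs a random walk from one oscillation to the next. Keeping this walk in a window of width $H$ costs a further $H^{-2}$ per oscillation. The window also takes up a fraction $H/\Lambda$ of the available interval. The two losses balance at $H=\Lambda^{1/3}$. A similar balance produces the exponent $1/3$ for branching random walks \cite{FZ}.

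Section \ref{sec-ex} turns this picture into an example. It refines the digit construction of \cite{DZ}; Gaussian weights and Euclidean balls were used in related discrete problems by Shao \cite{Sh1,Sh2}. Sections \ref{sec-flow}--\ref{sec-end} show that no measure does better. We cannot afford to lose a constant factor at each scale, so we replace induction on scales by a continuous flow. The flow is Eldan's stochastic localization \cite{El}. The monotonicity that we use is the one behind the heat flow, entropy and stochastic proofs of the Brascamp--Lieb inequality \cite{CLL,BCCT,CC,Le}, and Eldan and Mikulincer \cite{EM} used the same flow to study stability. The main additional idea is to let the Brascamp--Lieb exponents vary with the location and the scale, steered by the local masses of $\mu$.

\begin{remark}
We do not determine whether the second term has a limiting constant. Also, our threshold for $C$ depends on $\delta$. Thus Theorem \ref{ct} is not superseded when $C$ is fixed and $\delta$ tends to $0$ or $1$.
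\end{remark}

\subsection{Application to the fractal uncertainty principle}

Let $\mathcal F_hf(\xi)\coloneqq(2\pi h)^{-d/2}\int e^{-ix\cdot\xi/h}f(x)\,dx$, and write $X_h\coloneqq X+B(0,h)$. The argument of \cite[\S7]{CT}, recalled in Section \ref{sec-fup}, converts Theorem \ref{main} into the following bound.

\begin{corollary}\label{fup}
Let $\delta,\theta,C$ be as in Theorem \ref{main}. Suppose that, on scales $[h,1]$, the set $Y$ is $\delta$-regular with constant $C$ and the set $X$ is $\delta'$-regular with constant $C'$. Then
\[
\|1_{X_h}\mathcal F_h1_{Y_h}\|_{L^2\to L^2}\lesssim_{d,\delta,\delta',C,C'}h^{\frac38(d-\delta-\delta')+\frac\beta8},\qquad\beta\coloneqq\frac{\theta(1-\theta)\log\frac{27}{16}}{4\log C}.
\]
\end{corollary}

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ for $|A|\leq KB$, with subscripts showing what $K$ depends on. Conventions for suppressing subscripts are given in Sections \ref{sec-ex} and \ref{sec-flow}. Tensors carry the Hilbert--Schmidt norm, and $\one=(1,\dots,1)\in\R^m$. Throughout,
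\[
\kappa\coloneqq\kappa_\Psi,\qquad p\coloneqq n/m,\qquad\vartheta\coloneqq\theta(1-\theta),\qquad\Lambda\coloneqq2\log C,\qquad H\coloneqq\Lambda^{1/3},
\]
and $C$ is large depending on $d,\delta,\Psi$.

\section{Admissible systems, and a measure of large energy}\label{sec-ex}

Put $v_i\coloneqq Q^{-1/2}\psi_i$ and $c_{ik}\coloneqq v_i\cdot v_k$, so that $p\sum v_iv_i^T=\Id$.

\begin{lemma}\label{frame}
The $v_i$ are unit vectors, and the graph with edges $\{ik:c_{ik}\neq0\}$ is connected. The average of $1_I$ over all bases is $p\one$, and $\kappa>0$.
\end{lemma}

\begin{proof}
The symmetries in (a) preserve $Q$ and permute the bases. Hence $|v_i|$ and the proportion of bases containing $i$ do not depend on $i$. Summing over $i$ gives their values. If the graph were disconnected, every basis would contain the same number of indices from a given component, contrary to (b).

For a basis $I$, the Gram determinant of $(v_i)_{i\in I}$ is $e^{-2\kappa}$. By Hadamard's inequality $\kappa\geq0$, with equality only if these vectors are orthonormal. In that case any other $v_k$ would be a unit vector with integer coordinates in this basis. It would then be proportional to one of the $v_i$, which is excluded.
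\end{proof}

We now prove the upper bound in Theorem \ref{general}. In the rest of this section, implied constants depend only on $\Psi$ unless indicated.

Let $A$ be a large constant and $M\coloneqq\lfloor\exp((\Lambda-AH)/(1-\theta))\rfloor$. Put
\[
S\coloneqq\lfloor\sqrt{2\pi e}\,M\rfloor,\qquad N\coloneqq S^{1/\theta},\qquad\mathcal D\coloneqq\Z\cap[-M\sqrt H,M\sqrt H].
\]
For large $C$ we have $M\geq e^H$, $N\geq20M\sqrt H$ and $\{1,\dots,S\}\subset\mathcal D$. Let $g$ be the probability distribution on $\mathcal D$ proportional to $e^{-x^2/2M^2}$. Comparing sums with integrals gives
\[
\varphi(x)\coloneqq-\log(Sg(x))=\frac{x^2}{2M^2}-\varphi_0,\qquad\varphi_0=\frac12+O(e^{-H/3}).
\]
In particular $|\varphi|\leq H$ on $\mathcal D$.

Choose random digits $x_1,x_2,\dots$ as follows. As long as all the partial sums $\varphi(x_1)+\dots+\varphi(x_t)$ have stayed in $[-H,H]$, draw the next digit from $g$. After the first exit, draw all further digits uniformly from $\{1,\dots,S\}$. Every possible word of length $t$ then has probability between $e^{-2H}S^{-t}$ and $e^{2H}S^{-t}$. Let $\mu_0$ be the law of $\sum_lx_lN^{-l}$. Let $\mu$ be the product of $M^{-(1-\theta)/2}\mu_0$ with Lebesgue measure on $[-\frac1{2\sqrt d},\frac1{2\sqrt d}]^{\lfloor\delta\rfloor}$, regarded as a measure on $\R^d$.

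\begin{lemma}[Regularity]
If $A$ is a sufficiently large absolute constant, then $\mu$ is $\delta$-regular on all scales up to $1$ with constant $C$.
\end{lemma}

\begin{proof}
The cylinder of a word of length $t$ lies within $N^{-t}/10$ of $\sum_{l\leq t}x_lN^{-l}$. So distinct such cylinders are at least $N^{-t}/2$ apart. The children of a cylinder are labelled by between $M$ and $3M\sqrt H$ consecutive integers. Hence, for $x$ in the support of $\mu_0$ and $r=uN^{-t-1}$ with $t\geq0$ and $1\leq u\leq N$,
\[
\mu_0(B(x,r))=e^{O(H)}S^{-t-1}\min(u,M)=e^{O(H)}r^\theta\,\frac{\min(u,M)}{u^\theta}.
\]
The last fraction lies between $M/S$ and $M^{1-\theta}$. Passing to arbitrary centres and taking the product with the cube costs a factor $O_d(1)\leq e^H$. So $\mu$ is regular with constant $e^{O(H)}M^{(1-\theta)/2}\leq e^{O(H)-AH/2}C$, where the implied constants are absolute.
\end{proof}

\begin{lemma}[Energy]
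For $r=N^{-t}$ one has
\[
\En_\Psi(\mu,2r)\gtrsim_{C,d,\delta,\Psi}r^{(m-n)\delta}\exp\big(-t(\kappa+O(H^{-2}))\big).
\]
\end{lemma}

\begin{proof}
Give $y\in\Z^n$ the weight $\prod_ig(\psi_i(y))^p$, which is zero unless all $\psi_i(y)$ lie in $\mathcal D$. Where it is non-zero, this weight is proportional to $\exp(-y\cdot Qy/2M^2)$. Each $\psi_i$ is standard normal under the Gaussian law with covariance $Q^{-1}$. Comparison with integrals therefore shows that the total weight is $\mathcal Z=e^{-\kappa}+O(e^{-H/3})$.

Let $y_1,y_2,\dots$ be independent with law proportional to this weight. Consider the random walk in $\R^m$ with steps $(\varphi(\psi_i(y_l)))_{i\leq m}$. The steps have mean $O(e^{-H/3})$ and bounded fourth moments. They lie in the subspace
\[
\mathcal V\coloneqq\{(\psi_i\cdot B\psi_i)_{i\leq m}:B\text{ symmetric}\},
\]
as one sees by taking $B=y_ly_l^T/2M^2-\varphi_0Q^{-1}$. As $C\to\infty$ their covariance converges to a non-degenerate covariance on $\mathcal V$. This is because $yy^T$ has non-degenerate covariance among symmetric matrices when $y$ is a non-degenerate Gaussian.

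By Donsker's theorem, the walk started anywhere in $\mathcal V\cap[-H/2,H/2]^m$ has probability $\gtrsim1$ of staying in $[-H,H]^m$ for $\lceil H^2\rceil$ steps and ending in $[-H/2,H/2]^m$. So the walk started at $0$ stays in $[-H,H]^m$ for $t$ steps with probability $\gtrsim e^{-O(t/H^2)}$.

Each such confined sequence $(y_1,\dots,y_t)$ gives $m$ words $(\psi_i(y_l))_{l\leq t}$, with probabilities $P_i=\prod_lg(\psi_i(y_l))\geq e^{-H}S^{-t}$. Different sequences give different $m$-tuples of words. The $i$th cylinder lies within $r$ of $\psi_i(\sum_ly_lN^{-l})$. Summing over confined sequences and using $m(1-p)=m-n$, we get
\[
\En_\Psi(\mu_0,r)\geq\sum\prod_iP_i\geq(e^{-H}S^{-t})^{m-n}\sum\prod_iP_i^{p}\gtrsim_Cr^{(m-n)\theta}\mathcal Z^te^{-O(t/H^2)}.
\]
The cube contributes a factor $\gtrsim_{d,\Psi}r^{(m-n)\lfloor\delta\rfloor}$. To see this, let the variables in a basis range over a small neighbourhood of the origin.
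\end{proof}

Since $\log N=(\Lambda-O(H))/\vartheta$ and $H/\Lambda=H^{-2}$, the two lemmas give
\[
\beta_\Psi\leq\frac{\kappa+O(H^{-2})}{\log N}\leq\frac\vartheta\Lambda\big(\kappa+O(\Lambda^{-2/3})\big),
\]
which is the upper bound in Theorem \ref{general}.

\section{The energy as an integral over scales}\label{sec-flow}

We turn to the lower bound. Let $c_1\in(0,1]$ be a constant depending only on $\Psi$, to be chosen at the end of Section \ref{sec-end}, and put
\[
\beta_0\coloneqq\frac\vartheta\Lambda\big(\kappa+c_1\Lambda^{-2/3}\big).
\]
Suppose for contradiction that $\beta_\Psi(d,\delta,C)<\beta_0$ along a sequence $C\to\infty$. For each such $C$ we can find $T\geq e^\Lambda$ and a measure $\mu$, regular on scales $[r,1]$ with $r=e^{-T}$ and constant $C$, such that
\begin{equation}\label{large}
\En_\Psi(\mu,r)\geq r^{(m-n)\delta+\beta_0}.
\end{equation}
Until the end of Section \ref{sec-end}, $o(1)$ refers to this sequence, and implied constants may depend on $d,\delta,\Psi$. We put
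\[
\ell\coloneqq10\log\Lambda,\qquad L\coloneqq\Lambda^{1/10},
\]
and we call a number \emph{negligible} if it is $O(\Lambda^{-5})$.

\subsection{Sizes of processes}

We shall consider random processes $g(s)$, where $s\in[0,T]$ represents the scale $e^{-s}$. Write
\[
\av g\coloneqq\frac1T\int_\Lambda^{T-\Lambda}\E g(s)\,ds.
\]
Call $g$ \emph{tame} if $\sup_s\|g(s)\|_{L^q}\leq\Lambda^{o(1)}$ for each fixed $q<\infty$. Call it \emph{moderate} if these norms are $O_q(\Lambda^A)$ with $A$ independent of $q$. We use the following symbols for unspecified processes:
\begin{itemize}
\item $O_0$ is tame;
\item $O_1$ is moderate and has $\av{|g|^2}\leq\Lambda^{-1+o(1)}$;
\item $O_2$ is moderate and has $\av{|g|}\leq\Lambda^{-1+o(1)}$.
\end{itemize}
For any fixed $\epsilon,A>0$, a tame process exceeds $\Lambda^\epsilon$ at a given time with probability $O(\Lambda^{-A})$. Hence
\begin{equation}\label{tame}
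\av{|O_0\,g|}\leq\Lambda^{o(1)}\av{|g|}+O(\Lambda^{-10})\qquad\text{for moderate }g.
\end{equation}
It follows that $O_0O_1=O_1$ and $O_0O_2=O_2$. Also $O_1O_1=O_2$, and a tame $O_2$ process is $O_1$.

Since $T\geq e^\Lambda$, shifting a moderate process in time by $O(L)$ changes its average negligibly. The three classes are preserved by such shifts, by conditional expectations, and by averaging over a parameter in which the bounds are uniform. We use these facts without comment.

\subsection{Gaussian observations}

Give $V\coloneqq(\R^d)^n$ the norm $|y|^2=p\sum|\psi_i(y)|^2$. We identify $V$ isometrically with $\R^n\otimes\R^d$ so that $\psi_i$ becomes $B_i\coloneqq v_i^T\otimes\Id$. With $\Pi_i\coloneqq B_i^*B_i$ we have
\[
B_iB_k^*=c_{ik}\Id,\qquad p\sum_i\Pi_i=\Id.
\]
Sample $(x_1,\dots,x_m)$ from $\mu^m$ conditioned on the event defining $\En_\Psi(\mu,r)$. Let $\xi\in V$ be the point of least norm with $|x_i-B_i\xi|\leq r$ for all $i$. Let $\pi$ and $\pi_i$ be the laws of $\xi$ and $B_i\xi$. Then $|\xi|=O(1)$, each $B_i\xi$ is within $r$ of $X$, and by \eqref{large}
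\begin{equation}\label{ball}
\pi(B(y,r))\lesssim C^mr^{n\delta-\beta_0}\qquad(y\in V).
\end{equation}

Let $\mathsf B$ be an independent standard Brownian motion in $V$, and for $s\in\R$ put
\[
Z_s\coloneqq e^{-s}\mathsf B(e^{2s}),\qquad Y_s\coloneqq\xi+e^{-s}Z_s.
\]
Thus $Z_s$ is standard Gaussian, and $Y_s$ is an observation of $\xi$ at scale $e^{-s}$. Let $\GG_s$ be generated by $(Y_u)_{u\leq s}$, and write $\E_s\coloneqq\E[\,\cdot\mid\GG_s]$. The law of $\xi$ given $\GG_s$ is proportional to $\exp(-\frac12e^{2s}|Y_s-x|^2)\,d\pi(x)$.

For a compactly supported measure $\nu$ put
\[
h_\nu(y,s)\coloneqq\log\int\exp\big(-\tfrac12e^{2s}|y-x|^2\big)\,d\nu(x),\qquad D\coloneqq e^{-s}\nabla_y.
\]
We identify a function $G(y,s)$ with the process $G(Y_s,s)$. Define
\begin{gather*}
w\coloneqq Dh_\pi,\qquad\Gamma\coloneqq\Id+D^2h_\pi,\\
w_i\coloneqq(Dh_{\pi_i})(B_iy,s),\qquad\Gamma_i\coloneqq\Id+(D^2h_{\pi_i})(B_iy,s),\\
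\eta_i\coloneqq B_iw-w_i,\qquad\rho_i\coloneqq w_i-(Dh_\mu)(B_iy,s).
\end{gather*}
Then $-w$ and $\Gamma$ are the mean and covariance of $Z_s$ given $\GG_s$. The higher derivatives of $w$ are, up to sign, the higher conditional cumulants. The same holds for $w_i$ and $B_iZ_s$ given $B_iY_s$. By Jensen's inequality, $w$, $w_i$ and all their $D$-derivatives have all moments $O(1)$. Moreover $\E[\eta_i\mid B_iY_s]=0$.

By L\'evy's characterization (the innovations theorem), there is a $(\GG_s)$-Brownian motion $W$ with $dY_s=e^{-s}(2w\,ds+\sqrt2\,dW_s)$. So It\^o's formula reads
\[
dG=\LL G\,ds+\sqrt2\,DG\cdot dW,\qquad\LL\coloneqq\partial_s+2w\cdot D+\tr D^2.
\]
We have $\LL(FG)=F\LL G+G\LL F+2DF\cdot DG$. All the stochastic integrals below are martingales. In particular $\av{\LL G}$ is negligible when $G$ is moderate.

The following processes will be used throughout:
\begin{align*}
K_i&\coloneqq-h_{\pi_i}(B_iy,s)-\tfrac12|B_iw|^2-\tfrac12\tr\Pi_i\Gamma,&J_i&\coloneqq\tr\Pi_i\Gamma+|\eta_i|^2,\\
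R_i&\coloneqq h_{\pi_i}(B_iy,s)-h_\mu(B_iy,s),&E&\coloneqq p\sum_i|\eta_i|^2,\\
\phi_i&\coloneqq K_i+R_i-\delta s-\tfrac12\tr\Pi_i(\Gamma-\Gamma^2),&E'&\coloneqq p\sum_i|\rho_i|^2.
\end{align*}
One should think of $\phi_i$ as a smoothed version of $-\log\mu(B(x_i,e^{-s}))-\delta s$. We also put
\[
\Delta\coloneqq\phi_1-\phi_2,\qquad b\coloneqq\av E+\av{E'}.
\]

\begin{lemma}[Evolution equations]\label{ito}
We have $\LL w=-w$ and $\LL\Gamma=2(\Gamma-\Gamma^2)$. For a fixed polynomial $f$ and matrix $\Pi$,
\begin{equation}\label{poly}
\LL\tr\Pi f(\Gamma)=2\tr\Pi f'(\Gamma)(\Gamma-\Gamma^2)+O_0|D\Gamma|^2.
\end{equation}
Furthermore
\begin{align*}
\LL K_i&=J_i,&DK_i&=-\Gamma\Pi_iw+B_i^*\eta_i-\tfrac12D\tr\Pi_i\Gamma,\\
\LL R_i&=|\rho_i|^2+2\rho_i\cdot\eta_i,&DR_i&=B_i^*\rho_i.
\end{align*}
\end{lemma}

\begin{proof}
The first two identities express the fact that $\hat\xi\coloneqq\E_s\xi=Y_s+e^{-s}w$ and $\E_s\xi\xi^T=\hat\xi\hat\xi^T+e^{-2s}\Gamma$ are martingales; note that $D\hat\xi=e^{-s}\Gamma$. Since $\LL\Gamma$ commutes with $\Gamma$, \eqref{poly} follows.

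For $\nu$ on $\R^d$ we have $\partial_sh_\nu=-|Dh_\nu|^2-\tr D^2h_\nu-d$. Hence
\[
\LL\big(h_\nu(B_iy,s)\big)=|B_iw|^2-|B_iw-(Dh_\nu)(B_iy,s)|^2-d.
\]
Also $\LL\frac12|B_iw|^2=-|B_iw|^2+\tr\Pi_i(\Id-\Gamma)^2$. These give the formulas for $\LL K_i$ and $\LL R_i$. The gradients are computed directly.
\end{proof}

\begin{lemma}[Use of the hypotheses]\label{hyp}
We have $|\phi_i|\leq\Lambda/2+O_0$, the process $\rho_i$ is moderate, and $b\leq\beta_0+O(\Lambda^{-5})$. In particular $\eta_i$ and $\rho_i$ are $O_1$.
\end{lemma}

\begin{proof}
Let $0\leq s\leq T$. Covering $\R^d$ by balls of radius $e^{-s}$ gives
\[
\int e^{-e^{2s}|y-x|^2/4}\,d\mu(x)\lesssim Ce^{-\delta s}.
\]
Using a ball of radius $e^{-s}$ about a point of $X$ within $r$ of $B_i\xi$ gives
\[
\exp h_\mu(B_iY_s,s)\geq C^{-1}e^{-\delta s}e^{-(|Z_s|+2)^2/2}.
\]
These two bounds prove the first claim. They also show that the mean of $e^{e^{2s}|B_iY_s-x|^2/4}$, under the probability measure proportional to $e^{-e^{2s}|B_iY_s-x|^2/2}d\mu(x)$, is $O(C^2e^{(|Z_s|+2)^2/2})$. By Jensen's inequality $|(Dh_\mu)(B_iY_s,s)|^2\lesssim\Lambda+|Z_s|^2$. So $\rho_i$ is moderate.

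Since $K_i+R_i-\delta s$ is moderate and $\E[\rho_i\cdot\eta_i]=0$, Lemma \ref{ito} shows that $\av{J_i+|\rho_i|^2}-\delta$ is negligible. Multiplying by $p$ and summing, we find that $\av{\tr\Gamma}+b-n\delta$ is negligible.

Next, $K\coloneqq-h_\pi-\frac12|w|^2-\frac12\tr\Gamma$ satisfies $\LL K=\tr\Gamma$, by the same computation as for $K_i$. We have $\E K(0)=O(1)$, and \eqref{ball} gives $\E K(T)\geq(n\delta-\beta_0)T-O(\Lambda)$. Thus $\av{\tr\Gamma}\geq n\delta-\beta_0-O(\Lambda^{-5})$, and the bound on $b$ follows.
\end{proof}

We also need the fact that noise at fine scales is almost independent of observations at coarse scales. Let $A\geq e^{2(s+\ell)}$ be a symmetric operator on $V$. Put
\[
Y^A\coloneqq\xi+A^{-1}\big(\mathsf B(e^{2s})+N\big),
\]
where $N$ is a centred Gaussian with covariance $A-e^{2s}$, independent of $\xi$ and $\GG_s$. For $A=e^{2u}$ we can take $Y^A=Y_u$.

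\begin{lemma}[Decoupling]\label{decouple}
We have $\E[\xi\mid\GG_s,Y^A]=\E[\xi\mid Y^A]$. For every square integrable function $g$ of $(\xi,Y^A)$,
\[
\big\|\E_sg-\E_s\E[g\mid\xi]\big\|_{L^2}\leq\Lambda^{-10}\|g\|_{L^2}.
\]
\end{lemma}

\begin{proof}
The joint likelihood of the observations is $\exp(x\cdot AY^A-\frac12x\cdot Ax)$, which gives the first claim. Given $\xi$ and $\GG_s$, the standard Gaussian vector $A^{1/2}(Y^A-\xi)$ has mean $RZ_s$ and covariance $\Id-R^2$, where $R=e^sA^{-1/2}\leq e^{-\ell}$. In an eigenbasis of $R$, the conditional expectation therefore multiplies each non-constant Hermite polynomial by a factor of at most $e^{-\ell}=\Lambda^{-10}$. This bounds $\E[g\mid\xi,\GG_s]-\E[g\mid\xi]$ in $L^2$, and we apply $\E_s$.
\end{proof}

\section{The local dimension is nearly an integer}

We measure the failure of $B_iw=w_i$ by the tame process
\[
\dd\coloneqq\sum_i\sum_{a=0}^3|D^a\eta_i|.
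\]
Given $\xi$, a function $G$ of $Y_s$ is a function of the standard Gaussian vector $Z_s$, and $D$ is the gradient in $Z_s$. If $G_l$ is the component of degree $l$ in its Hermite expansion, then
\begin{equation}\label{hermite}
\E[|D^aG|^2\mid\xi]=\sum_ll(l-1)\cdots(l-a+1)\,\E[|G_l|^2\mid\xi].
\end{equation}

\begin{lemma}[Approximate product structure]\label{product}
For each fixed $\epsilon>0$,
\begin{equation}\label{interp}
\E[\dd^2\mid\xi]\lesssim_\epsilon\Lambda^\epsilon\,\E[E\mid\xi]+\Lambda^{-10}O_0.
\end{equation}
In particular $\dd=O_1$. Moreover
\[
\Gamma=\Id\otimes\Gamma_1+O(\dd),\qquad D\Gamma=O(\dd),\qquad D^2\Gamma=O(\dd).
\]
\end{lemma}

\begin{proof}
Apply \eqref{hermite} with $G=\eta_i$ and $a\leq3$. The terms with $l\leq\Lambda^{\epsilon/3}$ contribute at most $\Lambda^\epsilon\E[|\eta_i|^2\mid\xi]$. The others contribute $O_\epsilon(\Lambda^{-10})\E[|D^{a'}\eta_i|^2\mid\xi]$, if $a'$ is large enough in terms of $\epsilon$. This proves \eqref{interp}.

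We have $D\eta_i=B_i\Gamma-\Gamma_iB_i$. Since $\Gamma$ and $\Gamma_k$ are symmetric, it follows that
\[
c_{ik}(\Gamma_i-\Gamma_k)=B_i(D\eta_k)^*-(D\eta_i)B_k^*.
\]
By the connectivity in Lemma \ref{frame}, each $\Gamma_i-\Gamma_1$ is a fixed linear function of $D\eta_1,\dots,D\eta_m$. So is $\Gamma-\Id\otimes\Gamma_1$, because $\Gamma=p\sum B_i^*B_i\Gamma$. These differences and their first two derivatives are therefore $O(\dd)$.

Finally, $\Gamma_i$ is constant along $\ker B_i$, and $\ker B_1+\ker B_2=V$ because $v_1,v_2$ are not proportional. So the bounds on the derivatives of $\Gamma_1-\Gamma_2$ give $D\Gamma_1,D^2\Gamma_1=O(\dd)$. The claims about $D\Gamma$ and $D^2\Gamma$ follow.
\end{proof}

Let $f(x)\coloneqq3x^2-2x^3$, and define the \emph{local dimension}
\[
j\coloneqq\frac1n\tr f(\Gamma).
\]
The polynomial $f$ fixes $0$ and $1$ and has vanishing derivative at both points. This is why the errors in parts (ii)--(iv) below are $O_2$ rather than $O_1$.

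\begin{lemma}[Properties of the local dimension]\label{dim}
\leavevmode
\begin{itemize}
\item[(i)] The processes $\Gamma-\Gamma^2$, $\Gamma w$, $Dj$, $DK_i$ and $J_1-J_2$ are tame and $O_1$. The process $\LL j$ is tame and $O_2$, and $\LL j=12|\Gamma_1-\Gamma_1^2|^2+\dd\,O_1$.
\item[(ii)] We have $\operatorname{dist}(j,\Z)=O_2$ and $\tr\Pi_if(\Gamma)=j+O_2$.
\item[(iii)] We have $\LL\phi_i=j-\delta+O_2$ and $D\phi_i=O_1$. With $U\coloneqq\Gamma(\Pi_1-\Pi_2)w$,
\[
\LL\Delta=O_0\dd+O(E'),\qquad D\Delta=-U+O_0\dd+O(\sqrt{E'}).
\]
\item[(iv)] Uniformly for $\ell\leq t\leq3\ell$, the process $\E_sJ_i(s+t)-j(s)$ is tame and $O_2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{poly}, $\LL j=\frac{12}n|\Gamma-\Gamma^2|^2+O_0\dd^2$. Since $\av{\LL j}$ is negligible, $\Gamma-\Gamma^2=O_1$. The claims about $j$ now follow from Lemma \ref{product}.

Next, $\LL(\Gamma w)=-\Gamma w+O_1$ and $D(\Gamma w)=\Gamma^2-\Gamma+O_0\dd=O_1$. Hence $\LL|\Gamma w|^2\leq-|\Gamma w|^2+O_2$, and averaging gives $\Gamma w=O_1$. By Lemma \ref{product}, $\Gamma$ commutes with $\Pi_i$ up to $O(\dd)$, and $\tr(\Pi_1-\Pi_2)\Gamma=O(\dd)$. This gives the claims about $DK_i$ and $J_1-J_2$.

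(ii) Let $P_1$ be the spectral projection of $\Gamma_1$ onto the eigenvalues above $1/2$, and let $P\coloneqq\Id\otimes P_1$. Then $|\Gamma_1-P_1|\leq2|\Gamma_1-\Gamma_1^2|$, so $\Gamma=P+R$ with $R$ tame and $O_1$. Expanding,
\[
f(\Gamma)=P+PR+RP-2PRP+O_2.
\]
Since $\Pi_i$ commutes with $P$, the linear terms cancel in $\tr\Pi_if(\Gamma)$. So this trace equals $\operatorname{rank}P_1+O_2$. Its average over $i$ is $j$.

(iii) Lemma \ref{ito} gives
\[
\LL\phi_i=\tr\Pi_if(\Gamma)-\delta+|\eta_i+\rho_i|^2+O_0\dd^2,\qquad D\phi_i=-\Gamma\Pi_iw+B_i^*\rho_i+O_0\dd.
\]
Now use (i), (ii) and $\tr(\Pi_1-\Pi_2)f(\Gamma)=O_0\dd$.

(iv) Put $G_+\coloneqq\tr\Pi_i\Gamma(\Id-\Gamma)^2$ and $G_-\coloneqq\tr\Pi_i\Gamma^2(\Id-\Gamma)$. Then $J_i=j+G_+-G_-+O_2$ by (ii). By \eqref{poly},
\[
\LL G_\pm=\pm2G_\pm\mp6\tr\Pi_i(\Gamma-\Gamma^2)^2+O_0\dd^2=\pm2G_\pm+O_2.
\]
Integrate the equation for $G_-$ over $[s,s+t]$, and the one for $G_+$ over $[s+t,s+t+\ell]$. This gives
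\begin{align*}
\E_sG_-(s+t)&=e^{-2t}G_-(s)+O_2=O_2,\\
\E_sG_+(s+t)&=e^{-2\ell}\E_sG_+(s+t+\ell)+O_2=O_2.
\end{align*}
Finally $\E_sj(s+t)-j(s)=\int_0^t\E_s\LL j(s+u)\,du=O_2$, since $t\leq\Lambda^{o(1)}$.
\end{proof}

\section{Varying the exponents}

The process $E$ is the rate of loss in the Brascamp--Lieb inequality with all exponents equal to $p$. We now compare it with the rate of loss for other exponents.

For a positive definite operator $A$ on $V$, let $N$ be a centred Gaussian with covariance $A$, independent of $\xi$, and put
\[
\II(A)\coloneqq-\E\Big[\log\int\exp\big(N\cdot(x-\xi)-\tfrac12(x-\xi)\cdot A(x-\xi)\big)\,d\pi(x)\ \Big|\ \xi\Big].
\]
This is a function of $\xi$. We differentiate it using $d\,\E F(N)=\frac12\E\tr(dA\,\nabla^2F(N))$. The covariance terms cancel and leave
\begin{equation}\label{immse}
d\II(A)=\tfrac12\E\big[(\hat\xi-\xi)\cdot dA\,(\hat\xi-\xi)\mid\xi\big],\qquad\hat\xi\coloneqq\E[\xi\mid Y^A].
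\end{equation}
This is a pointwise form of the identity of Guo, Shamai and Verd\'u \cite{GSV,Ve}. Define $\II_i(u)$ in the same way, with $\xi,\pi,A$ replaced by $B_i\xi,\pi_i,e^{2u}$. Then
\[
\II_i'(u)=\E\big[|B_iZ_u+w_i(u)|^2\mid\xi\big].
\]

For $a\in(0,\infty)^m$ put
\[
A(a)\coloneqq p\sum_ia_iv_iv_i^T,\qquad e^{-2u_i(a)}\coloneqq v_i\cdot A(a)^{-1}v_i,\qquad p_i(a)\coloneqq pa_ie^{-2u_i(a)}.
\]
Then $p_i=a_i\partial_i\log\det A$, $0\leq p_i\leq1$ and $\sum p_i=n$. We abbreviate $\II(A(a)\otimes\Id)$ to $\II(a)$. In this section $\NN$ denotes a tame error of $L^2$ norm $O(\Lambda^{-10})$.

\begin{lemma}[Comparison with the marginals]\label{marg}
Let $u\geq s+\ell$ and $\min a_i\geq e^{2(s+\ell)}$. Then
\begin{gather}
\E_s\II_i'(u)=\E_sJ_i(u)+\NN,\qquad\E_s\tfrac d{du}\II(e^{2u}\one)=\E_s\tr\Gamma(u)+\NN,\label{rates}\\
2a_i\,\E_s\partial_i\II(a)\leq p_i(a)\,\E_sJ_i(u_i(a))+\NN.\label{dpi}
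\end{gather}
The derivatives $\II_i'$ and $a_i\partial_i\II$ have all moments $O(1)$.
\end{lemma}

\begin{proof}
We have $\E_u|B_iZ_u+w_i|^2=J_i(u)$ and $\E_u|Z_u+w|^2=\tr\Gamma(u)$. So \eqref{rates} follows from \eqref{immse} and Lemma \ref{decouple}.

For \eqref{dpi}, take $A=A(a)\otimes\Id$ and put
\[
g\coloneqq e^{2u_i}|B_i(\hat\xi-\xi)|^2,\qquad g'\coloneqq e^{2u_i}\big|\E[B_i\xi\mid B_iY^A]-B_i\xi\big|^2.
\]
The vector $e^{u_i}B_i(Y^A-\xi)$ is standard Gaussian and independent of $\xi$. Hence $g,g'$ have all moments $O(1)$, and $\E[g'\mid\xi]=\II_i'(u_i)$. By \eqref{immse}, $2a_i\partial_i\II=p_i\E[g\mid\xi]$. Since $\hat\xi$ is the conditional mean of $\xi$ given $\GG_s$ and $Y^A$, we have $\E_sg\leq\E_sg'$. Now apply Lemma \ref{decouple} to $g$ and $g'$, and use \eqref{rates}.
\end{proof}

Call $a$ a \emph{mode} if $\sigma(a)\coloneqq\frac12\max_i|\log a_i|\leq\ell$. Note that $|u_i(a)|\leq\sigma(a)$. For a mode $a$, writing $\bar s\coloneqq s+2\ell$, define
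\begin{align*}
M_a(s)&\coloneqq\sum_ip_i(a)\,\II_i(\bar s+u_i(a))-\II(e^{2\bar s}a),\\
N_a(s)&\coloneqq M_a(s)-M_\one(s)-\sum_i(p_i(a)-p)\,\II_i(\bar s),\\
\gamma(a)&\coloneqq\sum_ip_i(a)u_i(a)-\tfrac12\log\det A(a).
\end{align*}
By Lemma \ref{marg}, for $t\geq s$ we have
\begin{equation}\label{mono}
\E_sM_a'(t)\geq\NN,\qquad\E_sM_\one'(t)=\E_sE(t+2\ell)+\NN.
\end{equation}
Thus each $M_a$ is essentially increasing on average. The next lemma shows that a change of mode brings in a multiple of the local dimension.

\begin{lemma}[Change of mode]\label{change}
For a mode $a$, the process $N_a$ is tame, and
\[
\E_sN_a(s)=\gamma(a)j(s)+\sigma(a)G_a(s),
\]
where $G_a$ is tame and $O_2$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(a)$. We have
\[
N_a=\sum_ip_i\big(\II_i(\bar s+u_i)-\II_i(\bar s)\big)-\big(\II(e^{2\bar s}a)-\II(e^{2\bar s}\one)\big),
\]
which is tame by Lemma \ref{marg}. All the $O_2$ terms below are tame. By \eqref{rates} and Lemma \ref{dim}(iv), the first sum has conditional expectation $j\sum p_iu_i+\sigma O_2$. Since $\tr\Gamma=p\sum J_i-E$, the same results give
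\begin{equation}\label{ray}
\E_s\big(\II(e^{2(\bar s\pm\sigma)}\one)-\II(e^{2\bar s}\one)\big)=\pm n\sigma j+\sigma O_2.
\end{equation}

Join $e^{2(\bar s-\sigma)}\one$ to $e^{2\bar s}a$, and $e^{2\bar s}a$ to $e^{2(\bar s+\sigma)}\one$, by paths that are linear in the logarithms of the coordinates. Along these paths every coordinate is non-decreasing, and every $u_i$ lies in $[s+\ell,s+3\ell]$. We integrate \eqref{dpi}, using Lemma \ref{dim}(iv) and $\sum p_i\,d\log a_i=d\log\det A$. This gives
\begin{align*}
\E_s\big(\II(e^{2\bar s}a)-\II(e^{2(\bar s-\sigma)}\one)\big)&\leq\big(n\sigma+\tfrac12\log\det A(a)\big)j+\sigma O_2,\\
\E_s\big(\II(e^{2(\bar s+\sigma)}\one)-\II(e^{2\bar s}a)\big)&\leq\big(n\sigma-\tfrac12\log\det A(a)\big)j+\sigma O_2.
\end{align*}
Together with \eqref{ray}, these bound $\E_s(\II(e^{2\bar s}a)-\II(e^{2\bar s}\one))-\frac12j\log\det A(a)$ from above and from below by $\sigma O_2$.
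\end{proof}

Let $\eps_0>0$ be a constant depending only on $\Psi$, to be chosen later, and put
\[
\eps\coloneqq\eps_0/H,\qquad z\coloneqq(1,-1,0,\dots,0)\in\R^m.
\]
Write $\mathbf p(a)\coloneqq(p_i(a))_{i\leq m}$.

\begin{lemma}[Two families of modes]\label{modes}
\leavevmode
\begin{itemize}
\item[(i)] There are modes $a^\pm$ with $\sigma(a^\pm)=O(\eps)$, $\mathbf p(a^\pm)=p\one\pm\eps z$ and $\gamma(a^\pm)=\gamma_0\eps^2+O(\eps^3)$. Here $\gamma_0$ depends only on $\Psi$.
\item[(ii)] There are modes $a^I$, indexed by the bases, with $\gamma(a^I)=\kappa+O(\Lambda^{-9})$. There are also non-negative affine functions $q_I$ on $[-1,1]$, with slopes $O(\eps)$, such that
\[
\sum_Iq_I(\zeta)=1,\qquad\sum_Iq_I(\zeta)\,\mathbf p(a^I)=p\one+\eps\zeta z.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Note that $2\gamma(a)=\sum p_i\log(pa_i/p_i)-\log\det A(a)$.

(i) In the coordinates $x_i=\log a_i$, the derivative of $\mathbf p$ at $x=0$ is the matrix $(p1_{i=k}-p^2c_{ik}^2)_{i,k}$. Since $p\sum_kc_{ik}^2=1$, this is the Laplacian of a connected weighted graph. So it is invertible on $\{\sum x_i=0\}$. The inverse function theorem gives a smooth curve $x(t)$ in this hyperplane with $x(0)=0$ and $\mathbf p=p\one+tz$. Along the curve, each of $\sum p_ix_i$, $\sum p_i\log(p_i/p)$ and $\log\det A$ is smooth and $O(t^2)$. Take $t=\pm\eps$.

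(ii) Let $a^I_i=\Lambda^{10}$ for $i\in I$, and $a_i^I=1$ otherwise. By the Cauchy--Binet formula,
\[
\det A(a)=e^{-2\kappa}p^n\sum_{|J|=n}\det\big((\psi_i)_{i\in J}\big)^2\prod_{i\in J}a_i.
\]
At $a=a^I$ the term $J=I$ dominates, and its determinant is $\pm1$. Thus
\[
\det A(a^I)=e^{-2\kappa}p^n\Lambda^{10n}(1+O(\Lambda^{-10})),\qquad\mathbf p(a^I)=1_I+O(\Lambda^{-10}),
\]
which gives the value of $\gamma(a^I)$.

By Lemma \ref{frame}, the average of the $\mathbf p(a^I)$ is $p\one+O(\Lambda^{-10})$. By (b), for large $\Lambda$ the map $(t_I)\mapsto\sum t_I\mathbf p(a^I)$ from $\{\sum t_I=0\}$ to $\{\sum z_i=0\}$ has a linear right inverse of norm $O(1)$. We obtain the $q_I$ by using this inverse to correct the uniform weights.
\end{proof}

For a process $g$ write
\[
\nabla g(s)\coloneqq\frac{g(s+L)-g(s)}L.
\]
If $q$ is bounded and $g$ is moderate, then $\av{q\nabla g}=-\av{(\nabla q)\,g(\cdot+L)}$ up to a negligible error. We call this summation by parts. We can now state the main inequality, in which $\lambda$ and $\zeta$ steer the exponents.

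\begin{proposition}[Main inequality]\label{master}
There are non-negative tame processes $G_1=O_1$ and $G_2=O_2$ such that the following holds. For all $(\GG_s)$-adapted processes $\lambda\in[0,1]$ and $\zeta\in[-1,1]$,
\begin{equation}\label{m1}
\frac1L\int_0^L\av{\lambda\,E(\cdot+2\ell+t)}\,dt\geq-\kappa\av{\lambda\nabla j}-\av{|\nabla\lambda|G_2}-\Lambda^{-2+o(1)}
\end{equation}
and
\begin{equation}\label{m2}
\begin{split}
(1+2p^{-2}\eps^2)\,b\geq{}&-(\kappa-\gamma_0\eps^2)\av{\lambda\nabla j}-\eps\av{\zeta\nabla\Delta}\\
&-\av{|\nabla\lambda|G_2}-\eps\av{|\nabla\zeta|G_1}-\Lambda^{-2+o(1)}.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
We omit negligible errors. Let $q\geq0$ be bounded and adapted, and let $a$ be a mode. By \eqref{mono} we have $\av{q\nabla M_a}\geq0$. Sum by parts in $\av{q\nabla N_a}$. Since $\nabla q(s)$ is $\GG_{s+L}$-measurable, we may apply Lemma \ref{change} at time $s+L$. Summing by parts again, we obtain
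\begin{equation}\label{onemode}
\begin{split}
\av{q\nabla M_\one}\geq{}&-\gamma(a)\av{q\nabla j}-\sum_i(p_i(a)-p)\av{q\nabla\II_i(\cdot+2\ell)}\\
&-\sigma(a)\av{|\nabla q|\,|G_a(\cdot+L)|}.
\end{split}
\end{equation}
Note also that $\E_s\nabla j(s)=\frac1L\int_0^L\E_s\LL j(s+t)\,dt$ is $O_2$.

Sum \eqref{onemode} over the modes $a^I$ with the weights $q=\lambda q_I(0)$. The terms involving $\II_i$ cancel, and \eqref{mono} gives \eqref{m1}.

For \eqref{m2}, give $a^I$ the weight $\lambda q_I(\zeta)$, and give $a^\pm$ the weight $(1-\lambda)(1\pm\zeta)/2$. These weights $q_a$ sum to $1$, and by Lemma \ref{modes}
\begin{gather*}
\sum q_a\mathbf p(a)=p\one+\eps\zeta z,\qquad\sum q_a\gamma(a)=\gamma_0\eps^2+(\kappa-\gamma_0\eps^2)\lambda+O(\eps^3),\\
\sum\sigma(a)|\nabla q_a|\lesssim\ell\,(|\nabla\lambda|+\eps|\nabla\zeta|).
\end{gather*}
The average $\av{\nabla j}$ is negligible, and the $O(\eps^3)$ term contributes at most $\Lambda^{-2+o(1)}$. By \eqref{rates} and $\LL K_i=J_i$ we may replace $\II_i$ by $K_i$. Thus
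\begin{align*}
\av E\geq{}&-(\kappa-\gamma_0\eps^2)\av{\lambda\nabla j}-\eps\av{\zeta\nabla(K_1-K_2)(\cdot+2\ell)}\\
&-\av{(|\nabla\lambda|+\eps|\nabla\zeta|)G_2}-\Lambda^{-2+o(1)}.
\end{align*}
By Lemma \ref{dim}(i), $\LL(K_1-K_2)$, $D(K_1-K_2)$ and $\Gamma-\Gamma^2$ are tame and $O_1$. Hence
\[
(K_1-K_2)(s+2\ell)=\Delta(s)-(R_1-R_2)(s)+G(s),
\]
with $G$ tame and $O_1$. Summation by parts bounds $|\av{\zeta\nabla G}|$ by $\av{|\nabla\zeta||G(\cdot+L)|}$, and we set $G_1\coloneqq G_2+|G(\cdot+L)|$. Finally, Lemma \ref{ito} gives
\[
\eps|\av{\zeta\nabla(R_1-R_2)}|\leq\eps\sum_{i=1}^2\av{|\rho_i|^2+2|\rho_i||\eta_i|}\leq\av{E'}+2p^{-2}\eps^2\av E,
\]
since $\eps\leq p/2$. This proves \eqref{m2}.
\end{proof}

\section{Oscillations of the dimension and fluctuations of the mass}\label{sec-end}

We now choose $\lambda$ and $\zeta$. Fix a smooth function $\omega_0\colon\R\to[0,1]$ that vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. Put
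\[
\Lambda'\coloneqq\Lambda+2L,\qquad\omega\coloneqq\omega_0(\Delta/H),\qquad F\coloneqq\frac12+\frac{\phi_1+\phi_2}{2\Lambda'}\Big(1+\frac H{\Lambda'}\omega\Big).
\]
Let $\lambda$ be the nearest point to $F$ in $[0,1]$, and let $\zeta$ be the nearest point to $\Delta/(3H)$ in $[-1,1]$. Put
\[
\varpi\coloneqq(1-\omega)(1-\lambda),\qquad F^*\coloneqq(1-\omega)(1-F).
\]

By Lemma \ref{hyp}, at any given time we have $|\phi_1|,|\phi_2|\leq\Lambda'/2$ outside an event of probability $O(\Lambda^{-A})$, for every fixed $A$. When these bounds hold, $|\phi_1+\phi_2|\leq\Lambda'-|\Delta|$. Since $\omega\neq0$ forces $|\Delta|\geq H$, we then have $F\in[0,1]$, so that $\lambda=F$ and $\varpi=F^*$. The exceptional event contributes negligibly below.

As functions of $(\phi_1,\phi_2)$, the first and second derivatives of $F$ are $O(\Lambda^{-1})$ times the tame factor $1+(|\phi_1|+|\phi_2|)/\Lambda$. Those of $F^*$ are $O(H^{-1})$ times the same factor.

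\begin{lemma}[The weights vary slowly]\label{slow}
If $g$ is tame and $O_2$, then uniformly for $|t|\leq2L$,
\[
\av{|\lambda(\cdot+t)-\lambda||g|}=o(\Lambda^{-5/3}),\qquad\av{|\varpi(\cdot+t)-\varpi||g|}=o(\Lambda^{-1}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{dim}(iii), the drift part of $\phi_i(s+t)-\phi_i(s)$ is $L(O_0+O_2)$. The martingale part $S$ satisfies $S^2/L=O_2$, by the It\^o isometry and the Burkholder--Davis--Gundy inequality. Also $|S|\leq L+S^2/L$. Hence $\av{|\phi_i(\cdot+t)-\phi_i||g|}\leq L\Lambda^{-1+o(1)}$. The two averages are therefore at most $L\Lambda^{-2+o(1)}$ and $L\Lambda^{-4/3+o(1)}$.
\end{proof}

The next lemma is where the hypothesis $\delta\notin\Z$ enters. Its first part counts the drops of the local dimension. Its second part counts the rises that occur while $|\Delta|\leq2H$.

\begin{lemma}[Counting oscillations]\label{count}
We have
\begin{align}
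-\av{\lambda\nabla j}&\geq\frac\vartheta\Lambda\big(1+H^{-2}\av\omega\big)-o(\Lambda^{-5/3}),\label{c1}\\
\av{\varpi\,\LL j}&\geq\frac\vartheta\Lambda\av{1-\omega}-o(\Lambda^{-1}).\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Let $k\coloneqq\lfloor\delta\rfloor$ and $\delta^*\coloneqq2k+1-\delta$. By Lemma \ref{dim}(ii),
\begin{equation}\label{quad}
(j-\delta)(j-\delta^*)=\vartheta+(j-k)(j-k-1)\geq\vartheta-O_2.
\end{equation}
The operator $\partial_{\phi_1}+\partial_{\phi_2}$ annihilates $\Delta$. So Lemma \ref{dim}(iii) and the chain rule give
\[
\LL F=\chi\,(j-\delta)+\Lambda^{-1}O_2,\qquad DF=\Lambda^{-1}O_1,\qquad\text{where }\chi\coloneqq\frac1{\Lambda'}\Big(1+\frac H{\Lambda'}\omega\Big).
\]
The average of $\LL(F(j-\delta^*))$ is negligible, and $Dj=O_1$. Hence
\[
-\av{F\LL j}\geq\av{\chi(j-\delta)(j-\delta^*)}-\Lambda^{-2+o(1)}\geq\vartheta\av\chi-\Lambda^{-2+o(1)}.
\]
By Lemma \ref{slow},
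\[
\av{\lambda\nabla j}=\frac1L\int_0^L\av{\lambda\,\LL j(\cdot+t)}\,dt=\av{F\LL j}+o(\Lambda^{-5/3}).
\]
Since $1/\Lambda'=1/\Lambda-o(\Lambda^{-5/3})$, this proves \eqref{c1}.

In the same way, $\LL F^*=-(1-\omega)\chi\,(j-\delta)+H^{-1}O_2$ and $DF^*=H^{-1}O_1$. Averaging $\LL(F^*(j-\delta^*))$ and using \eqref{quad} gives \eqref{c2}.
\end{proof}

The drops of the dimension already account for almost all of $b$. So the defect must be much smaller wherever $\lambda$ is away from $1$.

\begin{lemma}[Small excess]\label{excess}
We have $\av{E'}=O(\Lambda^{-5/3})$. Uniformly for $0\leq t\leq L$,
\[
\av{(1-\lambda)\,\dd(\cdot+t)^2}\leq\Lambda^{-5/3+o(1)}.
\]
\end{lemma}

\begin{proof}
By \eqref{m1}, \eqref{c1} and Lemma \ref{slow}, we have $\av{\lambda E}\geq\kappa\vartheta/\Lambda-o(\Lambda^{-5/3})$. Subtracting this from the bound on $b$ in Lemma \ref{hyp} gives
\[
\av{(1-\lambda)E}+\av{E'}=O(\Lambda^{-5/3}).
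\]
Let $g$ be either $E$ or $\dd^2$. Both are tame and $O_2$, so Lemmas \ref{slow} and \ref{decouple} give
\[
\av{(1-\lambda)\,g(\cdot+t)}=\av{(1-\lambda(\cdot-\ell))\,\E[g\mid\xi]}+o(\Lambda^{-5/3}).
\]
The claim now follows from \eqref{interp}.
\end{proof}

We next show that each rise of the dimension moves $\Delta$ by a random amount of size comparable to $1$.

\begin{lemma}[Fluctuations]\label{fluct}
With $c\coloneqq(1-c_{12}^2)/81>0$,
\[
H^2L\av{|\nabla\zeta|^2}\geq c\,\frac\vartheta\Lambda\av{1-\omega}-o(\Lambda^{-1}).
\]
\end{lemma}

\begin{proof}
Recall that $U=\Gamma(\Pi_1-\Pi_2)w$. By Lemmas \ref{product} and \ref{dim}(i), $U$ is tame and $O_1$, and
\[
DU=-(v_1v_1^T-v_2v_2^T)\otimes(\Gamma_1-\Gamma_1^2)+O_0\dd,\qquad D^2U=O_0\dd.
\]
Since $|v_1v_1^T-v_2v_2^T|^2=2(1-c_{12}^2)$, Lemma \ref{dim}(i) gives
\[
|DU|^2=\tfrac16(1-c_{12}^2)\,\LL j+\dd\,O_1.
\]
By \eqref{hermite} and the inequality $l\leq1+l(l-1)$,
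\[
\E[|DU|^2\mid\xi]\leq\E[|U|^2+|D^2U|^2\mid\xi].
\]
Multiply this by $\varpi(s-\ell)$ and average. Lemmas \ref{decouple} and \ref{slow} then give
\[
\av{\varpi|U|^2}\geq\av{\varpi|DU|^2}-\av{\varpi|D^2U|^2}-o(\Lambda^{-1}).
\]
We have $\varpi\leq1-\lambda$. So Lemma \ref{excess} and Cauchy--Schwarz show that $\av{\varpi\,\dd\,|O_1|}\leq\Lambda^{-4/3+o(1)}$, which also covers the term with $D^2U$. By \eqref{c2}, we conclude that
\begin{equation}\label{vol}
\av{\varpi|U|^2}\geq\tfrac16(1-c_{12}^2)\frac\vartheta\Lambda\av{1-\omega}-o(\Lambda^{-1}).
\end{equation}

By Lemma \ref{dim}(iii), $\Delta(s+L)-\Delta(s)=S_1+S_2+S_3$, where
\begin{gather*}
S_1=-\sqrt2\int_s^{s+L}U\cdot dW,\qquad|S_3|\lesssim\int_s^{s+L}E'\,du,\\
S_2=\int_s^{s+L}O_0\dd\,du+\int_s^{s+L}\big(O_0\dd+O(\sqrt{E'})\big)\cdot dW.
\end{gather*}
The It\^o isometry, \eqref{tame} and Lemma \ref{excess} give
\[
\av{\varpi S_2^2}+L\av{|S_3|}\leq L^2\Lambda^{-5/3+o(1)}=o(L/\Lambda).
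\]
The It\^o isometry and Lemma \ref{slow} give $\av{\varpi S_1^2}=2L\av{\varpi|U|^2}+o(L/\Lambda)$. Since $S_1/\sqrt L$ is tame, replacing $|S_1|$ by $\min(|S_1|,L)$ changes this average negligibly. Also
\[
\min(|S_1+S_2+S_3|,L)^2\geq\tfrac13\min(|S_1|,L)^2-S_2^2-L|S_3|.
\]
Combining these facts with \eqref{vol}, we get
\[
\av{\varpi\min(L|\nabla\Delta|,L)^2}\geq\tfrac19(1-c_{12}^2)\,L\,\frac\vartheta\Lambda\av{1-\omega}-o(L/\Lambda).
\]
Finally, if $\varpi(s)\neq0$ then $|\Delta(s)|\leq2H$. As $L\leq H$, this implies $3HL|\nabla\zeta|\geq\min(L|\nabla\Delta|,L)$, and the lemma follows.
\end{proof}

We can now finish the proof of Theorem \ref{general}. Let $\Theta$ be the convex function with $\Theta(0)=0$ whose derivative at $x$ is the nearest point to $x/(3H)$ in $[-1,1]$. Thus $\zeta=\Theta'(\Delta)$. Since $0\leq\Theta''\leq1/(3H)$,
\[
\Theta(y)-\Theta(x)-\Theta'(x)(y-x)\geq\tfrac{3H}2\big(\Theta'(y)-\Theta'(x)\big)^2.
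\]
The process $\Theta(\Delta)$ is moderate, so $\av{\nabla\Theta(\Delta)}$ is negligible. Therefore
\[
-\av{\zeta\nabla\Delta}\geq\tfrac32HL\av{|\nabla\zeta|^2}-O(\Lambda^{-5}).
\]
On the other hand,
\[
\av{|\nabla\zeta|G_1}\leq\tfrac12HL\av{|\nabla\zeta|^2}+\frac{\av{G_1^2}}{2HL}=\tfrac12HL\av{|\nabla\zeta|^2}+o\Big(\frac1{H\Lambda}\Big).
\]
Insert these two bounds in \eqref{m2}, and apply Lemmas \ref{slow}, \ref{count} and \ref{fluct}. With $\eps=\eps_0/H$ we obtain
\[
(1+2p^{-2}\eps^2)\,b\geq\frac\vartheta\Lambda\Big((\kappa-\gamma_0\eps^2)\big(1+H^{-2}\av\omega\big)+c\eps_0H^{-2}\av{1-\omega}-o(H^{-2})\Big).
\]
By Lemma \ref{hyp}, $b\leq\frac\vartheta\Lambda(\kappa+c_1H^{-2})+O(\Lambda^{-5})$. Comparing the terms of order $H^{-2}$, we find that
\[
c_1+(2p^{-2}\kappa+\gamma_0)\eps_0^2\geq\kappa\av\omega+c\eps_0\av{1-\omega}-o(1)\geq\min(\kappa,c\eps_0)-o(1).
\]
The numbers $p,\kappa,\gamma_0,c$ depend only on $\Psi$. Choose $\eps_0>0$ so small that
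\[
c\eps_0\leq\min(\kappa,1),\qquad|2p^{-2}\kappa+\gamma_0|\,\eps_0\leq c/2,
\]
and set $c_1\coloneqq c\eps_0/4$. The previous inequality then fails for large $C$. This contradiction proves the lower bound in Theorem \ref{general}, and with it Theorem \ref{main}. \qed

\section{Deduction of the uncertainty principle}\label{sec-fup}

We prove Corollary \ref{fup}, following \cite[\S7]{CT}. Implied constants may depend on $d,\delta,\delta',C,C'$, and we may assume that $h\leq1/8$.

Let $\mu$ be a regular measure on $Y$. Then $1_{Y_h}(x)\lesssim h^{-\delta}\mu(B(x,2h))$. Since $\beta<\beta(d,\delta,C)$ by Theorem \ref{main},
\[
\|1_{Y_h}*1_{Y_h}\|_{L^2}^2\lesssim h^{3d-4\delta}\En(\mu,8h)\lesssim h^{3d-3\delta+\beta}.
\]
By Plancherel's theorem, $\mathcal F_h1_{Y_h}$ therefore maps $L^\infty$ to $L^4$ with norm $O(h^{d/2-3\delta/4+\beta/4})$. It also maps $L^1$ to $L^\infty$ with norm $O(h^{-d/2})$. By the Riesz--Thorin theorem, it maps $L^2$ to $L^8$ with norm $O(h^{-3\delta/8+\beta/8})$. The set $X_h$ has measure $O(h^{d-\delta'})$, so H\"older's inequality completes the proof. \qed

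\end{document}
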